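\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\T}{{\mathcal T}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\Pb}{\overline{\mathcal P}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\wpf}{\omega_{\rm WP}}
\newcommand{\Teich}{Teichm\"uller }
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

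\begin{document}

\title{Nonpositive curvature of compactified moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Deligne--Mumford compactification of moduli space, given any sufficiently large orbifold orders along its boundary, has a K\"ahler metric of nonpositive sectional curvature. In particular, the quotient of a mapping class group by large powers of all Dehn twists acts properly and cocompactly on a Hadamard manifold.
\end{abstract}
\maketitle

\section{Introduction and Statement of the theorem}

This paper concerns the analogy between \Teich space and a symmetric space, in which the mapping class group plays the part of a non-uniform lattice. In coarse geometry the analogy is borne out by the quasi-isometric rigidity theorem of Eskin--Masur--Rafi \cite{EMR} and Bowditch \cite{Bow}. Curvature has been more troublesome. The \Teich metric is not nonpositively curved \cite{Ma75}, the Weil--Petersson metric is incomplete, and in genus at least $3$ the mapping class group is not a CAT(0) group \cite{KL}. We show that moduli space nevertheless becomes a compact, nonpositively curved K\"ahler orbifold when its cusps are closed up.

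Let $S$ be a surface of genus $g$ with $n$ punctures and assume $\xi=3g-3+n\geq1$. Let $\T$ be its \Teich space, $\Mod(S)$ the group of mapping classes fixing each puncture, $\M$ the moduli space and $\Mb$ its Deligne--Mumford compactification. A \emph{system of orders} $k$ assigns to every essential simple closed curve $\gamma$ a positive integer $k_\gamma$ that depends only on the $\Mod(S)$--orbit of $\gamma$. Let $\Mb(k)$ be the compact orbifold obtained from $\Mb$ by adjoining, for each $\gamma$, a $k_\gamma$--th root of the local equation of the divisor where $\gamma$ is pinched (see \S\ref{Sec:Plumbing}).

\begin{theorem}\label{Thm:Main}
There is a constant $k_0=k_0(S)$ such that, whenever $\min k\geq k_0$, the orbifold $\Mb(k)$ has a K\"ahler metric with nonpositive curvature operator. The sectional curvature is nonpositive everywhere and negative over $\M$, the holomorphic sectional curvature is negative everywhere, and the boundary strata are totally geodesic.
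\end{theorem}

No divisibility is required of the orders. The proof does not give an explicit value of $k_0$.

Let $\DT(k)$ be the normal subgroup of $\Mod(S)$ generated by the powers $T_\gamma^{k_\gamma}$ of Dehn twists. A \emph{Hadamard manifold} is a complete, simply connected Riemannian manifold of nonpositive curvature.

\begin{corollary}\label{Cor:Group}
If $\min k\geq k_0$, then $\Mod(S)/\DT(k)$ acts properly and cocompactly, by holomorphic isometries, on a K\"ahler Hadamard manifold of complex dimension $\xi$, with quotient $\Mb$. In particular, it is a CAT(0) group and its rational cohomology is that of $\Mb$.
\end{corollary}

Every finite quotient of $\Mod(S)$ factors through one of these uniform lattices. Passing to finite covers removes the orbifold points.

\begin{corollary}\label{Cor:Manifold}
Every finite index subgroup of $\Mod(S)$ contains a finite index subgroup $\Gamma$ for which the Deligne--Mumford compactification $\Mb_\Gamma$ of $\T/\Gamma$ is a smooth projective variety with a K\"ahler metric of nonpositive sectional curvature. Its universal cover is Stein and is diffeomorphic to $\R^{2\xi}$. If $\xi\geq2$, every compact K\"ahler manifold homotopy equivalent to $\Mb_\Gamma$ is biholomorphic to $\Mb_\Gamma$ or to its conjugate.
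\end{corollary}

\subsection*{History and related results}
The model for Theorem~\ref{Thm:Main} is the Gromov--Thurston $2\pi$ theorem \cite{BlH}, by which long Dehn fillings of a cusped hyperbolic $3$--manifold are negatively curved. Hummel--Schroeder \cite{HS} closed the cusps of complex hyperbolic manifolds while keeping the curvature nonpositive. Irreducible lattices of higher rank have no such fillings, by Margulis's normal subgroup theorem. In this respect the mapping class group behaves like a lattice of rank one, although the strata along which it is filled cross one another and include products.

The groups $\Mod(S)/\DT(k)$ have been studied by other methods. Funar \cite{Fu} showed with quantum representations that they are usually infinite. Aramayona--Funar \cite{AF} and Eyssidieux--Funar \cite{EF} studied them as K\"ahler groups, the latter by way of the orbifolds $\Mb(k)$ and in connection with the Shafarevich conjecture. For suitably divisible $k$ they are acylindrically hyperbolic by Dahmani--Hagen--Sisto \cite{DHS} and hierarchically hyperbolic by Behrstock--Hagen--Martin--Sisto \cite{BHMS}. For punctured spheres they are quasi-isometrically rigid by Mangioni--Sisto \cite{MaS}. To our knowledge they were not known in general to be CAT(0).

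Compact K\"ahler manifolds of nonpositive curvature are scarce. Apart from locally symmetric spaces and products, the examples we know of come from branched covering constructions, notably those of Mostow--Siu \cite{MoS}, Zheng \cite{Zh}, Deraux \cite{De} and Stover--Toledo \cite{ST}. The closest antecedent of Theorem~\ref{Thm:Main} is in complexity two: for suitable orders $\Mb_{0,5}$ is a ball quotient \cite{DM}, and Zheng's surfaces are built on this example. Corollary~\ref{Cor:Manifold} provides examples in every dimension.

\subsection*{The grafting map}
The metric is canonical once a single function has been chosen. In \S\ref{Sec:Profile} we write down a smooth function $b\colon(4\pi^2/3,\infty)\to[0,\infty)$ that blows up at the left endpoint and vanishes for large arguments. Let
\[
\T(k)=\big\{X\in\T \;\big|\; k_\gamma\ell_\gamma(X)>4\pi^2/3\ \text{ for every }\gamma\big\},
\]
where $\ell_\gamma$ is hyperbolic length. For $X\in\T(k)$, let $\gr_k(X)$ be the Riemann surface obtained by inserting a flat cylinder of height $b(k_\gamma\ell_\gamma(X))$ along each geodesic $\gamma$. When $\min k$ is large, the geodesics with positive height are short and hence disjoint.

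\begin{theorem}\label{Thm:Graft}
If $\min k$ is large enough, $\gr_k\colon\T(k)\to\T$ is a diffeomorphism. It carries the Weil--Petersson symplectic form to a K\"ahler form, and this form extends to a smooth K\"ahler metric on $\Mb(k)$ with the curvature properties in Theorem~\ref{Thm:Main}.
\end{theorem}

Thus the metric equals the Weil--Petersson metric on any given compact part of $\M$ once $\min k$ is large.

Several ideas behind this construction are borrowed. Symplectically it is a cut in the sense of Lerman \cite{Le} by the moment maps $\ell_\gamma^2$ used by Mirzakhani \cite{Mi}. Changing the complex structure while keeping the symplectic form follows the toric theory of Guillemin \cite{Gu}. The symplectic nature of grafting is due to Krasnov--Schlenker \cite{KS}. The generating function of \S\ref{Sec:Generating} plays the role of the Liouville action of Zograf--Takhtajan \cite{ZT}, and its first order term in $\ell_\gamma^2$ is the one found by Obitsu--Wolpert \cite{OW}. The weights in \S\ref{Sec:Curvature} are modelled on Wolpert's estimates for the decay of the Green function across collars \cite{Wo19}.

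\subsection*{Outline of the proof}
The difficulty is that $\Mb$ has product strata. Near them some curvatures must tend to zero, at rates that depend on all the short curves at once. An asymptotic expansion with a single error term cannot determine their signs, so we look for an exact formula.

Section~\ref{Sec:Background} collects background. In Section~\ref{Sec:Real} we study projective structures near a stable curve that have real holonomy on each component. They form an analytic manifold that contains all the grafted surfaces, and on which the squared lengths of the short curves are independent coordinates. In Section~\ref{Sec:Generating} we construct an analytic function $\Psi$ on this manifold, and show that each monomial in its Taylor series involves only a connected piece of the dual graph. Our K\"ahler potential is a partial Legendre transform of $\Psi$ plus an explicit term.

Section~\ref{Sec:Curvature} is the heart of the paper. We compute the curvature of this Legendre transform and compare each component with an exponential of distance in the dual graph. Section~\ref{Sec:Covers} supplies smooth finite covers, and the theorems are proved in Section~\ref{Sec:Closing}.

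\section{Background}\label{Sec:Background}

\subsection{Curvature}
For a K\"ahler form $i\ddb\Phi$, with $g_{I\bar J}=\Phi_{I\bar J}$ in holomorphic coordinates, put
\begin{equation}\label{Eq:N}
N_{I\bar JK\bar L}=\Phi_{I\bar JK\bar L}-\sum g^{\bar MM'}\Phi_{IK\bar M}\Phi_{\bar J\bar LM'},
\qquad
Q(A)=\sum N_{I\bar JK\bar L}A^{I\bar J}A^{K\bar L},
\end{equation}
where $A$ is Hermitian. The curvature operator vanishes on bivectors of type $(2,0)+(0,2)$, and on real bivectors of type $(1,1)$ it is a negative multiple of $Q$. So it is nonpositive if $Q\geq0$. The plane spanned by $\re v$ and $\re v'$ corresponds to $A=i(v\otimes\bar v'-v'\otimes\bar v)\neq0$. Hence all sectional curvatures are negative if $Q$ is positive definite. The latter condition is Siu's very strong negativity \cite{Siu}.

For the Weil--Petersson metric, $Q$ is positive definite. Indeed, let $\mu_I$ be a basis of harmonic Beltrami differentials and $A(x,y)=\sum A^{I\bar J}\mu_I(x)\bar\mu_J(y)$. By the Tromba--Wolpert formula \cite{Wo86}, $Q(A)$ is a positive multiple of
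\[
\iint G(x,y)\big(A(x,x)A(y,y)+|A(x,y)|^2\big),
\]
where $G$ is the kernel of $(2-\Delta)^{-1}$. This kernel is positive both pointwise and as an operator.

We need one more positivity statement. Consider the \Teich space of a punctured surface, with a holomorphic family of local coordinates $z$ at one puncture. Near this puncture the hyperbolic metric is
\[
\frac{|d\zeta|}{|\zeta|\,(c-\log|\zeta|)},\qquad \zeta=z+O(z^2),
\]
where $c$ is a function on \Teich space.

\begin{theorem}[Takhtajan--Zograf \cite{TZ}, Wolpert {\cite{Wo07}}]\label{Thm:TZ}
The form $-i\ddb c$ is positive definite. It is a positive multiple of the Takhtajan--Zograf form of the puncture.
\end{theorem}

\subsection{Projective structures}
We refer to \cite{Du} for this subject. Let $\calP\to\T$ be the space of marked complex projective structures on $S$ whose Schwarzian derivative, relative to the chart $\log z$, has at most a simple pole at each puncture. It is a holomorphic affine bundle modelled on $T^*\T$. Holonomy is a local biholomorphism from $\calP$ to the variety of characters that are parabolic at the punctures \cite{Luo}. Near the Fuchsian section, real holonomy characterizes that section.

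Let $\Omega$ be Goldman's holomorphic symplectic form on $\calP$. By Wolpert's formula and its complexification \cite{Wo85,Pl}, we may normalize it so that
\[
\Omega=\frac1\pi\sum d\ell_\gamma\wedge d\tau_\gamma
\]
in complex Fenchel--Nielsen coordinates. Grafting cylinders of heights $b_\gamma\geq0$ along pants curves of a hyperbolic surface $X$ gives a projective structure. Its holonomy is obtained from that of $X$ by replacing $\tau_\gamma$ by $\tau_\gamma+ib_\gamma$ \cite{Mc}. Therefore, on grafted structures,
\begin{equation}\label{Eq:Omega}
\re\Omega=\wpf(X),\qquad \im\Omega=\frac1\pi\sum d\ell_\gamma\wedge db_\gamma .
\end{equation}
We have chosen the direction of twisting so that grafting adds $+ib_\gamma$. Since grafting shortens $\gamma$, this makes $\wpf$ a positive multiple of the Weil--Petersson K\"ahler form.

A local holomorphic section $Z_0$ identifies $\calP$ with $T^*\T$ by $Z\mapsto Z-Z_0$. Let $\theta$ be the resulting tautological $1$--form. We scale the pairing of quadratic differentials with tangent vectors by a universal constant so that the following holds.

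\begin{theorem}[Kawai \cite{Ka}; Takhtajan \cite{Ta} for punctured surfaces]\label{Thm:Kawai}
We have $\Omega=-i\,d\theta+\eta$, where $\eta$ is the pullback of a holomorphic $2$--form on the base.
\end{theorem}

In particular, $-i\bar\partial\theta=\wpf$ on the Fuchsian section.

\subsection{Plumbing coordinates}\label{Sec:Plumbing}
The facts recalled here can be found in \cite{Ma76,HK,Wo13}. Let $X_0$ be a stable curve and $\calG$ its dual graph. The vertices of $\calG$ are the components $Y$ of $X_0$, regarded as punctured surfaces. Its edge set is the set $\sigma$ of nodes. We use the same letter for a node and for the curve that is pinched to it.

At each end $e$ of a node, let $z_e$ be a multiple of the standard cusp coordinate, such that $|z_e|<1$ lies inside the horocycle of length one. Deform each $Y$ by Beltrami differentials with parameters $s_Y=(s_i)$, compactly supported away from these discs. Then open the node $a$ with ends $e,e'$ by the equation $z_ez_{e'}=t_a$. This gives curves $X_p$, where $p=(s,t)$ ranges over a small polydisc $B$, and $B$ is an orbifold chart of $\Mb$. Write $B^*=\{\prod t_a\neq0\}$ and $w_a=\log t_a$.

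The \emph{local group} $I(X_0)<\Mod(S)$ is the stabilizer of $X_0$, with a marking, in augmented \Teich space. It is an extension of the finite group ${\rm Aut}(X_0)$ by the group generated by the twists $T_a$, $a\in\sigma$. The corresponding chart of $\Mb(k)$ has coordinates $(s,u)$, where $t_a=u_a^{k_a}$. Its group is $I(X_0)/\langle T_a^{k_a}\rangle$.

A quadratic differential on $X_p$ is \emph{regular} if it has at most simple poles at the punctures of $S$ and, in each neck, has the form $h(z_e,z_{e'})(dz_e/z_e)^2$ with $h$ holomorphic. Regular differentials form a holomorphic vector bundle over $B$ with frame $ds_i$, $dw_a$. The coefficient of $ds_i$ is an integral over a compact part of the relevant component. The coefficient of $dw_a$ is a fixed nonzero multiple of the constant Laurent coefficient of $h(z_e,t_a/z_e)$.

Let $\Pb\to B$ be the space of projective structures on the curves $X_p$ whose Schwarzians relative to the charts $\log z$ are of this form in the necks and at the punctures. It is an affine bundle modelled on the regular differentials, and over $B^*$ it is locally $\calP$. It has a holomorphic section, because $B$ is Stein and the sheaf of regular differentials on a stable curve has no first cohomology. Let $Z_*\in\Pb$ be the Fuchsian structure on the components of $X_0$.

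\section{Real Holonomy Near a Stable Curve}\label{Sec:Real}

Fix $X_0$. In this section and the next we work near $Z_*$ and shrink neighborhoods when needed. The holonomy of a structure in $\Pb$ on a component $Y$ can be read off from a compact part of $Y$. So it is holomorphic on $\Pb$, including where some $t_a$ vanish. Define a holomorphic function $\mu_a$, with $\mu_a(Z_*)=0$, by writing the squared trace of the holonomy around $a$ as $4\cosh^2(\pi\sqrt{\mu_a})$. When $t_a=0$, the method of Frobenius shows that $\mu_a=2h(0,0)$, where $h$ is the Schwarzian in the neck.

Let $\calR\subset\Pb$ be the set of structures whose holonomy on every component is real. On $\calR$ the function $\mu_a$ is real, and we denote it by $m_a$.

For $\sigma'\subset\sigma$, let $\calG(\sigma')$ be the subgraph with all the vertices and with edge set $\sigma'$. Let $K$ be a connected component of it. The variables \emph{belonging to $K$} are the $s_Y$ for $Y\in K$, the $t_a$ for edges $a$ of $K$, their conjugates, and the $m_a$ for all $a\in\sigma$ having an endpoint in $K$.

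\begin{lemma}\label{Lem:Real}
Near $Z_*$, the set $\calR$ is a real analytic manifold with coordinates $(s,t,m)$. On the locus where $t_a=0$ for all $a\notin\sigma'$, the projective structure on the part of the curve corresponding to $K$ depends only on the variables belonging to $K$.
\end{lemma}

\begin{proof}
Let $d=\xi-|\sigma|$. Near the Fuchsian one, the holonomies of the components are determined by the $\mu_a$ and by $2d$ complex Fenchel--Nielsen coordinates $\kappa$ of interior curves. They are real exactly when $\kappa$ and $\mu$ are real. Consider the map
\[
(\im\kappa,\mu)\in\R^{2d}\times\C^\sigma
\]
on the fiber of $\Pb$ over $0$. Its source and target have the same dimension. A vector in the kernel of its derivative at $Z_*$ does not change $\mu$, so on each $Y$ it is a quadratic differential with at most simple poles. It is then a vertical tangent vector to $\calP(Y)$ that is also tangent to the Fuchsian section, and so it vanishes. Thus $(s,t,\im\kappa,\mu)$ are coordinates on $\Pb$, which proves the first statement.

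The same argument applies to the part of the curve corresponding to $K$ alone, with a separate $\mu$ at each end of a node outside $\sigma'$. It shows that a structure on this part with real holonomies is determined by the conformal structure and the values of $\mu$.
\end{proof}

At a point of $\calR$ the holonomy of each component preserves a disc. Pulling back its hyperbolic metric gives a metric on a large compact part of the component, which depends analytically on $(s,t,m)$. We put this metric in normal form on the annulus $A_e=\{1/4<|z_e|<1/2\}$ at an end $e$ of a node $a$.

The holonomy around $A_e$ is close to a parabolic. The generator of its centralizer pulls back to a holomorphic vector field on $A_e$, which at $Z_*$ is a multiple of $z_e\partial_{z_e}$. So there is a unique coordinate $\zeta_e$ in which this field is a multiple of $\zeta_e\partial_{\zeta_e}$ and for which $\log(\zeta_e/z_e)$ has mean zero on the circles $|z_e|={\rm const}$. The holonomy is the time $2\pi$ map of $i\zeta_e\partial_{\zeta_e}$ and is real, so this rotation field preserves the metric. A rotationally invariant hyperbolic metric with this holonomy has the form
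\begin{equation}\label{Eq:Collar}
\frac{\sqrt{m_a}}{\sin\big(\sqrt{m_a}\,(c_e-\log|\zeta_e|)\big)}\,\frac{|d\zeta_e|}{|\zeta_e|}.
\end{equation}
The expression is analytic in $m_a$ across $0$. Evaluating it at one point shows that $c_e$ is an analytic function on $\calR$. By construction, $c_e$ depends only on the projective structure of the component containing $e$. For a node $a$ with ends $e,e'$ we put $c_a=c_e+c_{e'}$.

\begin{lemma}\label{Lem:Graft}
Let $X_j$ be hyperbolic surfaces converging to $X_0$ in $\Mb$. Let $Z_j$ be obtained from $X_j$ by grafting along the curves of $\sigma$, with arbitrary heights $b_a\geq0$ depending on $j$. Then the underlying Riemann surfaces also converge to $X_0$. If they are identified with $X_{p_j}$, where $p_j\to0$, then $Z_j\to Z_*$ in $\Pb$. For large $j$ we have $Z_j\in\calR$ and
\begin{equation}\label{Eq:Neck}
\ell_a(X_j)=2\pi\sqrt{m_a},\qquad c_a-\log|t_a|=\frac{\pi+b_a}{\sqrt{m_a}}.
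\end{equation}
\end{lemma}

\begin{proof}
There are compact sets exhausting the components of $X_0$ that embed in $X_j$ with bi-Lipschitz constants tending to one. The images miss the pinched geodesics, and their complements consist of annuli and punctured discs. They therefore embed in $Z_j$ in the same way, and this characterizes convergence in $\Mb$. As maps to $X_{p_j}$, the embeddings subconverge to automorphisms of $X_0$, which preserve $Z_*$. So the projective charts of $Z_j$ converge on compact sets to those of $Z_*$. Hence $Z_j\to Z_*$. The holonomy on each component is that of $X_j$, so $Z_j\in\calR$ and $\ell_a=2\pi\sqrt{m_a}$.

For large $j$ the annuli $A_e$ and $A_{e'}$, and thus the neck between them, lie in the union of the grafted cylinder with the two halves of the standard collar of $a$. The coordinates $\zeta_e$ and $\zeta_{e'}$ extend over this union as standard annulus coordinates, so their product is constant. The mean of $\log(\zeta_e/z_e)$ is the same on every circle in the neck, and likewise for $e'$. Hence $\zeta_e\zeta_{e'}=z_ez_{e'}=t_a$.

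By \eqref{Eq:Collar}, the edge of the cylinder on the side $e$ is at $c_e-\log|\zeta_e|=\pi/(2\sqrt{m_a})$, and likewise for $e'$. The cylinder has circumference $2\pi\sqrt{m_a}$ and height $b_a$, so $\log|\zeta_e|$ changes by $b_a/\sqrt{m_a}$ across it. Adding these three quantities gives \eqref{Eq:Neck}.
\end{proof}

\section{The Generating Function}\label{Sec:Generating}

Consider a monomial in $s,\bar s,t,\bar t,m$, and let $\sigma'$ be the set of $a$ for which $t_a$ or $\bar t_a$ occurs in it. We call the monomial \emph{connected} if all its variables belong to a single component of $\calG(\sigma')$.

\begin{theorem}\label{Thm:Psi}
There are a holomorphic section $Z_0$ of $\Pb$ and a real analytic function $\Psi(s,t,m)$ near the origin with the following properties.
\begin{enumerate}
\item We have $\Psi_{m_a}=-2c_a$. Over $B^*$ we have $\Omega=-i\,d\theta$, and on $\calR$
\[
\theta=\partial_p\Big(\Psi+\sum_a m_a(w_a+\bar w_a)\Big),
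\]
where $\partial_p$ is the holomorphic differential in $p$ with $m$ held fixed.
\item Every monomial in the Taylor series of $\Psi$ is connected.
\item $\Psi(s,0,0)$ is a potential for the product of the Weil--Petersson metrics of the components.
\item If $Y$ is an endpoint of $a$, the Hermitian form $h_{a,Y}=\big(\Psi_{m_as_i\bar s_j}(0)\big)$ in the variables $s_Y$ is positive definite.
\item If $a\neq a'$ have a common endpoint, then $\Psi_{m_am_{a'}}(0)>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: Construction.} Start with a section $Z_0$ whose Schwarzian has constant Laurent coefficient zero in every neck. Write $\theta=\sum\theta_i\,ds_i+\sum\theta_a\,dw_a$. The coefficients are holomorphic on $\Pb$. Since $\mu_a=2h(0,0)$ when $t_a=0$, there is a constant $\lambda\ne0$ such that $\theta_a-\lambda\mu_a$ is divisible by $t_a$.

The grafted structures of Lemma~\ref{Lem:Graft}, with positive heights, depend injectively on $2\xi+|\sigma|$ real parameters, and this is the dimension of $\calR$. So they fill a nonempty open subset of $\calR$. On it, \eqref{Eq:Omega} and \eqref{Eq:Neck} give
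\[
\im\Omega=\sum_a dm_a\wedge d(c_a-\re w_a).
\]
By analyticity this holds on all of $\calR$ over $B^*$. Define
\[
\alpha=2\re\theta-2\sum_a m_a\,d\re w_a-2\sum_a c_a\,dm_a .
\]
Theorem~\ref{Thm:Kawai} gives $\im\Omega=-d\re\theta+\im\eta$, so $d\alpha=2\im\eta$.

Now $\alpha$ is the sum of $2\sum\re\big((\lambda-1)m_a\,dw_a\big)$ and a form that is analytic on all of $\calR$. Since $\eta$ is pulled back from the base, the contraction of $d\alpha$ with $\partial/\partial m_a$ vanishes. Letting $t_a\to0$ shows that $\lambda=1$. Thus $\alpha$ is analytic on $\calR$. It follows that $\eta$ is bounded and extends to a closed holomorphic form on $B$.

Write $\eta=-i\,d\beta$, with $\beta$ a holomorphic $1$--form on $B$, and replace $Z_0$ by $Z_0-\beta$. This replaces $\theta$ by $\theta+\beta$ and makes $\eta$ vanish. Then $\alpha$ is closed, so $\alpha=d\Psi$. Comparing coefficients gives (1).

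Finally, remove from $\Psi$ all monomials that are purely holomorphic or purely antiholomorphic in $(s,t)$ and do not involve $m$. Their sum is pluriharmonic, so (1) persists after changing $Z_0$ by a closed holomorphic $1$--form. Neither change affects the fact that $\mu_a(Z_0)=0$ when $t_a=0$.

\smallskip
\emph{Step 2: Connectedness.} Take a monomial of $\Psi$, let $\sigma'$ be as above, and restrict to the locus where $t_a=0$ for $a\notin\sigma'$.

Suppose first that the monomial contains some $m_a$. We have $\Psi_{m_a}=-2c_e-2c_{e'}$. By Lemma~\ref{Lem:Real}, each of these two terms involves only variables belonging to one component of $\calG(\sigma')$, and $m_a$ belongs to that component too. So the monomial is connected.

Otherwise it contains both holomorphic and antiholomorphic variables. If it is not connected, it contains a holomorphic variable $y$ belonging to a component $K$ and an antiholomorphic variable $\bar y'$ belonging to another. Now $\Psi_{s_i}=\theta_i$ and $t_a\Psi_{t_a}=\theta_a-m_a$. The coefficient of $\theta$ corresponding to $y$ is a linear functional, independent of $y'$, of the restriction of $Z-Z_0$ to the part of the curve corresponding to $K$. There $Z$ is independent of $y'$ by Lemma~\ref{Lem:Real}, and $Z_0$ is holomorphic in $y'$. So $\Psi_{y\bar y'}=0$ on our locus, a contradiction. This proves (2).

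\smallskip
\emph{Step 3: Positivity.} When $t=0$ and $m=0$, the point of $\calR$ is the Fuchsian structure on each component. So $i\ddb\Psi(s,0,0)=-i\bar\partial\theta$ is the Weil--Petersson form, which is (3). At these points $c_e$ is the function of Theorem~\ref{Thm:TZ}. Together with $\Psi_{m_a}=-2c_a$ this gives (4).

For (5), put $s=0$ and $t=0$, and vary $m_{a'}$ alone. By Lemma~\ref{Lem:Real}, only the components at the ends of $a'$ change. Let $Y$ be one of them, and let $y$ be the derivative at $m_{a'}=0$ of the logarithm of the area density. This function is defined on all of $Y$ and satisfies the linearized curvature equation $\Delta y=2y$.

By the method of Frobenius, each $\zeta_e$ extends to a holomorphic coordinate $z_e+O(z_e^2)$ at the puncture, analytic in the parameter. The same holds at the punctures of $S$, where $m=0$. Put $r=c_e-\log|z_e|$, and use a dot for the derivative in $m_{a'}$. Differentiating \eqref{Eq:Collar} gives
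\[
y=\frac{\dot m}{3}\,r^2-\frac{2\dot c_e}{r}+O(|z_e|),
\]
where $\dot m=1$ at the ends of $a'$ and $\dot m=0$ at the other cusps. So $y\to+\infty$ in the former cusps and $y\to0$ in the latter. By the maximum principle $y>0$. In a cusp of the latter kind, comparison with the solution $1/r$ gives $y\geq\varepsilon/r$ for some $\varepsilon>0$. Hence $\dot c_e<0$. Thus each end of $a$ contributes a nonnegative amount to $\Psi_{m_am_{a'}}(0)=-2\dot c_a$, and an end on a common vertex contributes a positive amount.
\end{proof}

\section{Curvature is Negative}\label{Sec:Curvature}

\subsection{The grafting heights}\label{Sec:Profile}
Let $x_0=(2\pi/3)^2$. Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $x\geq x_0$ define
\[
f(x)=\frac1\pi\Big(x^{3/2}-x_0^{3/2}\,\chi\Big(\frac{x-x_0}{L}\Big)\Big),
\qquad
\psi(x)=\exp\Big(-\int_x^\infty\frac{dy}{f(y)}\Big).
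\]
The second derivative of the term involving $\chi$ is $O(L^{-2})$, so we may fix $L$ large enough that $f''>0$. We have $f(x_0)=0$ and $f'(x_0)=1$. Hence $\psi$ extends smoothly across $x_0$ with a simple zero, and $\psi'>0$. Define $b$ by
\[
b(2\pi\sqrt x)=-\tfrac12\sqrt x\,\log\psi(x)-\pi .
\]
Since $f\leq x^{3/2}/\pi$, with equality for large $x$, the function $b$ has the properties stated in the introduction.

For a node $a$ put $m_a^0=x_0/k_a^2$. For $m>m_a^0$ define $\varphi_a$ and, up to a constant, $V_a$ by
\[
\varphi_a(m)=k_a^{-3}f(k_a^2m),\qquad V_a'(m)=-k_a\log\psi(k_a^2m).
\]
Then
\begin{equation}\label{Eq:V}
V_a''=-\frac1{\varphi_a},\qquad V_a'(m)=\frac{2\big(\pi+b(2\pi k_a\sqrt m)\big)}{\sqrt m}.
\end{equation}
With constants independent of $k_a$, we have
\begin{equation}\label{Eq:phi}
\varphi_a\asymp m^{3/2}\min(1,k_a^2m-x_0),\qquad \varphi_a'\asymp m^{1/2},\qquad \varphi_a''\asymp m^{-1/2}.
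\end{equation}

\subsection{The local model}
Define
\[
F(p,m)=\Psi(s,t,m)+\sum_a\Big(V_a(m_a)+m_a(w_a+\bar w_a)\Big).
\]
A point of $\calR$ is \emph{critical} if $t_a\neq0$, $m_a>m_a^0$ and $F_{m_a}=0$ for every $a$. The Hessian of $F$ in $m$ is $\Psi_{mm}-{\rm diag}(1/\varphi_a)$. So, in a small box around the origin that does not depend on $k$, the function $F$ is strictly concave in $m$. The critical points in this box form a graph $m=m(p)$ over an open subset of $B^*$. Put
\[
\Phi(p)=F(p,m(p)).
\]

\begin{proposition}\label{Prop:Curvature}
There are a neighborhood of $Z_*$ in $\calR$ and a constant $C$, both independent of $k$, such that the following holds at each critical point in this neighborhood. The form $i\ddb\Phi$ is positive, and its metric is within a factor $C$ of
\[
\sum_i|ds_i|^2+\sum_a\varphi_a(m_a)\,|dw_a|^2 .
\]
Its curvature form $Q$ is positive definite, and its holomorphic sectional curvature is at most $-1/C$.
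\end{proposition}

The proof takes the rest of this section. The symbols $O$ and $o$ refer to a critical point tending to $Z_*$, uniformly in $k$. Note that $m_a\to0$ forces $k_a\to\infty$. We write $\varphi_a$ for $\varphi_a(m_a)$ and put $\nu_a=\varphi_a'/\sqrt{\varphi_a}$. By \eqref{Eq:phi},
\begin{equation}\label{Eq:Limits}
\varphi_a\to0,\qquad \nu_a\sqrt{\varphi_a}\to0,\qquad \nu_a\to\infty,\qquad\varphi_a''\to\infty .
\end{equation}
Also, for every $q$,
\begin{equation}\label{Eq:Flat}
|t_a|=o(\varphi_a^q).
\end{equation}
Indeed, at a critical point $|t_a|^2=O(e^{-V_a'})$. We have $V_a'\geq2\pi/\sqrt{m_a}$, so for $k_a\geq4q$ we get $e^{-V_a'}\leq e^{-\pi/\sqrt{m_a}}\psi(k_a^2m_a)^{2q}$. Since $\psi(x)=O(\min(1,x-x_0))$, the estimate follows from \eqref{Eq:phi}.

\subsection*{Step 1: Distance in the dual graph}
Give the edge $a$ of $\calG$ the length $\log(1/\varphi_a)$. An \emph{index} $I$ is either a coordinate $s_i$, placed at the vertex to which it belongs, or a node $a$, placed at the midpoint of its edge. Define
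\[
\rho(I_1,\dots,I_r)=\exp\big(-{\rm diam}\{I_1,\dots,I_r\}\big),
\]
with the value $1$ for fewer than two indices. Then
\begin{equation}\label{Eq:rho}
\rho(I,M)\rho(M,J)\leq\rho(I,J),\qquad \rho(a,I)\leq\sqrt{\varphi_a}\quad(I\neq a).
\end{equation}
We say a matrix is $O(\rho)$ if its $(I,J)$ entry is $O(\rho(I,J))$, and similarly for $o(\rho)$. By \eqref{Eq:rho} these classes behave under products as the notation suggests. By the Neumann series, if $\Lambda^{-1}=O(\rho)$ then
\begin{equation}\label{Eq:Inverse}
\big(\Lambda+o(\rho)\big)^{-1}=\Lambda^{-1}+o(\rho).
\end{equation}

We differentiate in the coordinates $(s,w,m)$, using the constant vector fields
\[
E_i=\frac{\partial}{\partial s_i},\qquad E_a=\sqrt{\varphi_a}\,\frac{\partial}{\partial m_a},\qquad E_a'=\frac1{\sqrt{\varphi_a}}\,\frac{\partial}{\partial w_a},
\]
whose coefficients are frozen at the point under study. The \emph{leading term} of a derivative of $\Psi$ along such fields is defined to be $0$ if one of them is primed. Otherwise it is the same derivative, along the same fields, evaluated at the origin.

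\begin{lemma}\label{Lem:Decay}
Let $r\leq4$, and let $U_1,\dots,U_r$ be among these fields and their conjugates, with indices $I_1,\dots,I_r$.
\begin{enumerate}
\item The derivative $d^r\Psi(U_1,\dots,U_r)$ equals its leading term plus $o(\rho(I_1,\dots,I_r))$. The leading term vanishes unless there is one vertex at which all the coordinates among the $I_j$ lie and which is an endpoint of all the nodes among them.
\item If $0\leq q\leq r$ and $I_1,\dots,I_q$ are nodes, then
\[
d^r\Psi(U_1,\dots,U_r)=O\Big(\sqrt{\varphi_{I_1}\cdots\varphi_{I_q}}\;\rho(I_{q+1},\dots,I_r)\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Group the monomials of $\Psi$ according to the set $\sigma'$, and use Theorem~\ref{Thm:Psi}(2).

The group with $\sigma'=\emptyset$ contributes only if no field is primed and there is a vertex as in (1). Its contribution is then a partial derivative, continuous at the origin, multiplied by one factor $\sqrt{\varphi_a}$ for each $U_j$ whose index is a node $a$. This factor is the exponential of minus the distance from $a$ to that vertex. Both estimates follow for this group.

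A nonempty $\sigma'$ that occurs is connected. It contributes only if it contains the index of each primed field, and every other index lies at, or has an endpoint at, one of its vertices. Derivatives of this group in $s$, $w$ and $m$ are $O(\prod_{c\in\sigma'}|t_c|)$. Any two of the indices are joined by a path made of edges of $\sigma'$ and at most two half-edges, the latter coming from fields $E_a$. Each field $E_a$ supplies the factor $\sqrt{\varphi_a}$ for its own half-edge. By \eqref{Eq:Flat}, the product of the $|t_c|$ supplies all the other factors required in (1) and (2), cancels the factors $1/\sqrt{\varphi_a}$ of the primed fields, and leaves a factor $o(1)$.
\end{proof}

\subsection*{Step 2: An adapted frame}
Define
\[
\hat v_I=E_I+\sum_a\gamma_{aI}E_a'
\]
by the conditions $d^2F(\hat v_I,E_c)=0$ for all nodes $c$. These say that $\hat v_I$ is tangent to the graph $m=m(p)$. We have
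\[
d^2F(E_a',E_c)=\delta_{ac}+o(\rho(a,c)),\qquad d^2F(E_I,E_c)=-\delta_{Ic}+d^2\Psi(E_I,E_c),
\]
and the last term is both $O(\rho(I,c))$ and $o(1)$. So by \eqref{Eq:Inverse} the $\gamma_{aI}$ are uniquely determined, and
\begin{equation}\label{Eq:gamma}
\gamma_{aI}=O(\rho(a,I)),\qquad\gamma_{aI}=\delta_{aI}+o(1).
\end{equation}
Let $v_I$ be the projection of $\hat v_I$ to $B$. The $v_I$ form a basis of vectors of type $(1,0)$, and from now on all tensors are written in this basis.

By \eqref{Eq:rho} and \eqref{Eq:gamma}, Lemma~\ref{Lem:Decay} remains true when some of the $U_j$ are the vectors $\hat v_I$, $v_I$ or their conjugates. The leading term is computed by discarding their primed components. To see this, note that replacing $I$ by $a$ in a list increases $\rho$ by at most the factor $1/\rho(a,I)$, and that $\gamma_{ca}=O(\sqrt{\varphi_a})$ for $c\neq a$.

\subsection*{Step 3: The metric and its inverse}
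Let $H_{ac}=-d^2F(E_a,E_c)$ and $P=H^{-1}$. The matrix $H$ is real and symmetric.

\smallskip\noindent
\textbf{Claim.} The entries of $P$ are positive, and $P_{ac}\asymp\rho(a,c)$.

\begin{proof}[Proof of Claim]\renewcommand{\qedsymbol}{$\blacksquare$}
By Lemma~\ref{Lem:Decay}, $H={\rm Id}-\Theta+o(\rho)$. Here $\Theta_{ac}=\Psi_{m_am_c}(0)\,\rho(a,c)$ if $a\neq c$ have a common endpoint, and $\Theta_{ac}=0$ otherwise. By Theorem~\ref{Thm:Psi}(5), these coefficients are positive.

The $(a,c)$ entry of $\sum_j\Theta^j$ is a sum of positive weights over walks from $a$ to $c$ through adjacent edges. A shortest path shows that it is at least a constant times $\rho(a,c)$. Erasing loops from a walk of $j$ steps leaves at most $|\sigma|$ steps. Each erased step contributes a factor at most $\varepsilon$, where $\varepsilon=o(1)$. So the weight of the walk is $O\big(\varepsilon^{\max(0,j-|\sigma|)}\rho(a,c)\big)$. There are at most $|\sigma|^j$ walks of $j$ steps, so the sum is $O(\rho(a,c))$. Now apply \eqref{Eq:Inverse}.
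\end{proof}

Since $\hat v_I$ is $d^2F$--orthogonal to the $m$--directions,
\[
g_{I\bar J}=d^2F\big(\hat v_I,\bar{\hat v}_J\big)=d^2\Psi(v_I,\bar v_J)+H_{IJ},
\]
where $H_{IJ}=0$ unless both indices are nodes. Let $g^Y$ be the Weil--Petersson metric of the component $Y$ at $s=0$. Lemma~\ref{Lem:Decay}, Theorem~\ref{Thm:Psi}(3) and \eqref{Eq:Inverse} give
\begin{equation}\label{Eq:g}
g=\Big(\bigoplus_Y g^Y\Big)\oplus H+o(\rho),\qquad
g^{-1}=\Big(\bigoplus_Y (g^Y)^{-1}\Big)\oplus P+o(\rho).
\end{equation}
As $H\to{\rm Id}$, this and \eqref{Eq:gamma} prove the first assertion of Proposition~\ref{Prop:Curvature}.

We also need the diagonal more precisely. By Lemma~\ref{Lem:Decay}(2), both $g$ and $H$ have $(a,a)$ entry $1+O(\varphi_a)$, and the other entries of that row are $O(\sqrt{\varphi_a})$. Taking Schur complements,
\begin{equation}\label{Eq:Diagonal}
P_{aa}=1+O(\varphi_a),\qquad g^{\bar aa}=1+O(\varphi_a).
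\end{equation}

\subsection*{Step 4: A formula for the curvature}
Subscripts on $F$ now denote derivatives along the $\hat v_I$ and their conjugates. A subscript after a semicolon denotes a derivative along $E_a$.

Displace the critical point by $\hat v+u$, where $\hat v$ is tangent to the graph and $u$ lies in the $m$--directions. The terms of the Taylor series of $F$ that involve $u$ begin with
\[
-\tfrac12H(u,u)+\tfrac12\,d^3F(\hat v,\hat v,u).
\]
The maximum of this expression over $u$ is $\frac18P\big(d^3F(\hat v,\hat v,\cdot),d^3F(\hat v,\hat v,\cdot)\big)$, and the remaining terms affect the critical value only in order at least five. Thus $d^3\Phi(v,v,v)=d^3F(\hat v,\hat v,\hat v)$ and
\[
d^4\Phi(v,v,v,v)=d^4F(\hat v,\hat v,\hat v,\hat v)+3P\big(d^3F(\hat v,\hat v,\cdot),d^3F(\hat v,\hat v,\cdot)\big).
\]
Polarizing and substituting in \eqref{Eq:N}, we obtain
\begin{equation}\label{Eq:Curvature}
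\begin{split}
N_{I\bar JK\bar L}=F_{I\bar JK\bar L}
&+\sum P_{ac}F_{I\bar J;a}F_{K\bar L;c}
+\sum P_{ac}F_{I\bar L;a}F_{K\bar J;c}\\
&+\sum P_{ac}F_{IK;a}F_{\bar J\bar L;c}
-\sum g^{\bar MM'}F_{IK\bar M}F_{\bar J\bar LM'} .
\end{split}
\end{equation}
We refer to the first, second, third and fourth sums in this formula.

A third or fourth derivative of $F$ is the corresponding derivative of $\Psi$, plus a \emph{$V$--term} that is present only when all the indices are the same node $a$. By \eqref{Eq:V}, the $V$--term of order three is $\nu_a$ and that of order four is $\varphi_a''-2\nu_a^2$.

\subsection*{Step 5: The diagonal entry at a node}
We show that, for every node $a$,
\begin{equation}\label{Eq:Node}
N_{a\bar aK\bar L}=\varphi_a''\,\delta_{Ka}\delta_{La}+O(\rho(K,L)).
\end{equation}
Expand \eqref{Eq:Curvature} into derivatives of $\Psi$ and $V$--terms. The terms involving only $\Psi$ are $O(\rho(K,L))$, by Lemma~\ref{Lem:Decay} and \eqref{Eq:rho}.

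Consider a product of one $V$--term $\nu_c$ with a third derivative of $\Psi$. Let $I',J'$ be the two free indices of the latter. Its remaining index is contracted with the row $c$ of $P$ or of $g^{-1}$. The off-diagonal entries of this row are $O(\sqrt{\varphi_c})$. For the diagonal entry, Lemma~\ref{Lem:Decay}(2) supplies the same factor. So the product is $O\big(\nu_c\sqrt{\varphi_c}\,\rho(I',J')\big)$. The two free indices of the $V$--term are equal. Therefore either $K=L$, or $I',J'$ are $K,L$ in some order. In both cases the product is $O(\rho(K,L))$, by \eqref{Eq:Limits}.

A product $\nu_a\nu_c$ with $c\neq a$ occurs only in the first sum, with $K=L=c$. It is multiplied by $P_{ac}=O(\sqrt{\varphi_a\varphi_c})$ and so is bounded. The remaining terms occur only when $K=L=a$. By \eqref{Eq:Diagonal} they add up to
\[
\varphi_a''-2\nu_a^2+3\nu_a^2P_{aa}-\nu_a^2g^{\bar aa}=\varphi_a''+O(\nu_a^2\varphi_a)=\varphi_a''+o(1).
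\]
This proves \eqref{Eq:Node}.

\subsection*{Step 6: The remaining entries}
Put $\lambda_I=1$ if $I$ is a coordinate and $\lambda_a=\nu_a$ for a node. Define
\[
W(I,J)=\lambda_I\lambda_J\,\rho(I,J),\qquad \|A\|^2=\sum W(I,J)\,|A^{I\bar J}|^2 .
\]
In this step $A$ is Hermitian and $A^{a\bar a}=0$ for every node $a$. We show that
\begin{equation}\label{Eq:Rest}
Q(A)\geq c_0\|A\|^2
\end{equation}
for a constant $c_0>0$. Call a contribution to $N_{I\bar JK\bar L}$ \emph{negligible} if it is $o\big(\sqrt{W(I,J)W(K,L)}\big)$. It then contributes $o(\|A\|^2)$ to $Q(A)$.

The $V$--terms in $F_{I\bar JK\bar L}$ and in the first sum do not contribute to $Q(A)$. The rest of the first sum is negligible, because Lemma~\ref{Lem:Decay}(2) bounds its two factors by $o(\rho(I,J))$ and $o(\rho(K,L))$. The fourth derivative of $\Psi$ is $O\big(\sqrt{\rho(I,J)\rho(K,L)}\big)$. It is negligible if one of the indices is a node, since $\nu_a\to\infty$. So by Lemma~\ref{Lem:Decay}(1), what remains of it is the fourth derivative at the origin, for four coordinates of one component.

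For the other three sums, put
\[
\beta(I,K;M)=\sqrt{\lambda_I\rho(I,M)\,\lambda_K\rho(K,M)} .
\]
The triangle inequality gives
\begin{equation}\label{Eq:CS}
\beta(I,K;M)\,\rho(M,M')\,\beta(J,L;M')\leq\sqrt{W(I,J)W(K,L)} .
\end{equation}
The same holds with $K$ and $L$ interchanged on the left. Every third derivative of $F$ with indices $I,K,M$ is $O(\beta(I,K;M))$. The part coming from $\Psi$ is $o(\beta(I,K;M))$ if $I$ or $K$ is a node. Hence, up to $o(\beta(I,K;M))$, this derivative equals
\begin{itemize}
\item $\nu_a$, if $I=K=M=a$;
\item the leading term of the derivative of $\Psi$, if $I$ and $K$ are coordinates of one component;
\item zero in all other cases.
\end{itemize}
When $M$ is a node $a$, these values are the same whether the last derivative is along $E_a$, $\hat v_a$ or $\bar{\hat v}_a$. By \eqref{Eq:CS}, we may substitute these values in the three sums, and replace $g^{-1}$ by the block diagonal matrix in \eqref{Eq:g}, at a negligible cost.

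After this substitution, the third sum cancels the part of the fourth sum in which $M$ and $M'$ are nodes. The rest of the fourth sum combines with the fourth derivatives of $\Psi$ to give the Weil--Petersson curvature forms $Q_Y$ of the components. Let $A_Y$ be the diagonal block of $A$ in the variables $s_Y$. We have shown that
\begin{equation}\label{Eq:Main}
Q(A)=\sum_YQ_Y(A_Y)+\sum_{a,c}P_{ac}\sum (B_a)_{I\bar L}(B_c)_{K\bar J}A^{I\bar J}A^{K\bar L}+o(\|A\|^2).
\end{equation}
Here $B_a$ is block diagonal. It has the entry $\nu_a$ at the node $a$, the block $\sqrt{\varphi_a}\,h_{a,Y}$ at each endpoint $Y$ of $a$, and zeros elsewhere.

A \emph{block} of indices is either a single node or the set of coordinates of one component. By Theorem~\ref{Thm:Psi}(4), each nonzero block of $B_a$ is positive definite. Fix a block $\mathsf I$ of $B_a$ and a block $\mathsf J$ of $B_c$. Since $A^{K\bar L}=\overline{A^{L\bar K}}$, their contribution to \eqref{Eq:Main} is $P_{ac}$ times the squared norm of the $(\mathsf I,\mathsf J)$ block of $A$, taken with respect to $B_a\otimes\bar B_c$. As $P_{ac}>0$, every such contribution is nonnegative.

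Now let $\mathsf I\neq\mathsf J$ be any two blocks, and join them by a shortest path in $\calG$. Let $a=\mathsf I$ if $\mathsf I$ is a node, and otherwise let $a$ be the first edge of the path. Choose $c$ in the same way at the other end. The $\mathsf I$ block of $B_a$ is comparable to $\lambda_{\mathsf I}\rho(\mathsf I,a)$ times the identity, and similarly for $\mathsf J$ and $c$. By the Claim, the corresponding contribution is comparable to the squared norm of the $(\mathsf I,\mathsf J)$ block of $A$ multiplied by
\[
\lambda_{\mathsf I}\,\rho(\mathsf I,a)\,\rho(a,c)\,\rho(c,\mathsf J)\,\lambda_{\mathsf J}=W(\mathsf I,\mathsf J).
\]
This controls the off-diagonal blocks of $A$. The blocks $A_Y$ are controlled by the positive definite forms $Q_Y$. This proves \eqref{Eq:Rest}.

\begin{proof}[Proof of Proposition~\ref{Prop:Curvature}]
The metric was estimated in Step 3. Given a Hermitian $A$, let $A'$ be obtained from it by setting the entries $A^{a\bar a}$ to zero. By \eqref{Eq:Node} and the symmetry of $N$,
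\[
Q(A)=Q(A')+\sum_a\varphi_a''|A^{a\bar a}|^2+O\Big(\sum_a|A^{a\bar a}|\cdot\Big(\|A'\|+\sum_a|A^{a\bar a}|\Big)\Big).
\]
Since $\varphi_a''\to\infty$, the error is absorbed. By \eqref{Eq:Rest}, $Q(A)$ is at least a constant times $\|A'\|^2+\sum\varphi_a''|A^{a\bar a}|^2$. So $Q$ is positive definite, and $Q(A)$ is at least a constant times $\sum_I|A^{I\bar I}|^2$. Taking $A=v\otimes\bar v$ for a unit vector $v$ bounds the holomorphic sectional curvature.
\end{proof}

\section{Smooth Covers}\label{Sec:Covers}

The next lemma is needed only for Corollary~\ref{Cor:Manifold}. It is a version of results of Looijenga \cite{Lo} and Boggi--Pikaart \cite{BP}. We include a proof along Looijenga's lines, because we need to know the orders.

\begin{lemma}\label{Lem:Level}
For every $N\geq3$ there are a finite index normal subgroup $\Gamma_N<\Mod(S)$ and a system of orders $k$, all divisible by $N$, such that for every marked stable curve $X_0$,
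\[
\Gamma_N\cap I(X_0)=\big\langle T_a^{k_a}\;\big|\;a\in\sigma\big\rangle .
\]
\end{lemma}

\begin{proof}
Cyclic subgroups of $\pi_1(S)$ are separable, and there are finitely many orbits of multicurves. So there is a finite characteristic cover $S'\to S$ with the following property. For each component $Y$ of the complement of a multicurve, the image of each boundary subgroup of $\pi_1(Y)$ in the deck group has index at least $3$ in the image of $\pi_1(Y)$. Let $\Gamma_N$ consist of the mapping classes that have a lift acting trivially on $H_1(S';\Z/N)$. Put $k_\gamma=Nd_\gamma$, where $d_\gamma$ is the degree with which the lifts of $\gamma$ cover it. Then $T_\gamma^{k_\gamma}\in\Gamma_N$.

Conversely, let $h\in\Gamma_N\cap I(X_0)$, with lift $h'$ acting trivially modulo $N$. Some power of $h'$ is a multitwist about the preimage $\sigma'$ of $\sigma$, with equal exponents on the lifts of each curve. By \cite{Iv}, $h'$ is pure, so it is itself such a multitwist. If its exponent on the lifts of $a$ is $n_a$, then $h=\prod T_a^{d_an_a}$. We must show that $N$ divides $n_a$.

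Let $a'$ be a lift of $a$. We claim that, in the dual graph of $\sigma'$, the edge $a'$ lies on two cycles with no other edge in common. If $a'$ is a loop, take it twice. Otherwise, the lifts of $a$ form a subgraph whose components are edge-transitive, with all valences at least $3$. The edge connectivity of a connected edge-transitive graph is its least valence \cite{Wa}; multiple edges cause no difficulty, as all multiplicities are equal. The claim follows from Menger's theorem.

Represent the two cycles by classes $u,v\in H_1(S')$. The intersection number of $h'u-u$ with $v$ is $\pm n_a$. So $N$ divides $n_a$.
\end{proof}

\section{Closing the cusps}\label{Sec:Closing}

Let $\Gr_k\colon\T(k)\to\calP$ be the projective grafting map with the heights $b(k_\gamma\ell_\gamma)$, so that $\gr_k$ is its projection to $\T$. It is equivariant. It is smooth, because it is continuous and its holonomy is smooth. Each height is a function of the corresponding length, so \eqref{Eq:Omega} gives
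\begin{equation}\label{Eq:Pullback}
\Gr_k^*\Omega=\wpf .
\end{equation}
In particular, $\Gr_k$ is an immersion.

\begin{lemma}\label{Lem:Cover}
Let $X_0$ be a stable curve and $\calR_0$ a neighborhood of $Z_*$ in $\calR$. There is a neighborhood $\calU$ of $0$ in $B$ such that the following holds when $\min k$ is large. If $X\in\T(k)$ and $\gr_k(X)$ is identified with $X_p$, where $p\in\calU$, then $\Gr_k(X)$ is a critical point in $\calR_0$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $X_j$ with $p_j\to0$ and $\min k\to\infty$. After passing to a subsequence, $X_j$ converges in $\Mb$. The curves that are not pinched have lengths bounded below, so for large $j$ they are not grafted. By Lemma~\ref{Lem:Graft}, the limit is $X_0$, and $\Gr_k(X_j)\in\calR_0$ for large $j$. Moreover $m_a>m_a^0$ by the definition of $\T(k)$. By Theorem~\ref{Thm:Psi}(1), \eqref{Eq:Neck} and \eqref{Eq:V},
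\[
F_{m_a}=-2c_a+V_a'(m_a)+2\log|t_a|=0 .
\]
So $\Gr_k(X_j)$ is critical, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Graft}]
For each stable curve, smooth ones included, choose a compact $\calR_0$ inside the neighborhood of Proposition~\ref{Prop:Curvature}, and take $\calU$ from Lemma~\ref{Lem:Cover}. Finitely many of the sets $\calU$ cover $\Mb$. Assume $\min k$ is large enough for all of them.

\smallskip
\emph{Step 1: The metric on $\T$.} Over $\calU$, the immersion $\Gr_k$ takes values in the graph $m=m(p)$, which has the same dimension as $\T$. So $\gr_k$ is a local diffeomorphism. On this graph $\theta=\partial\Phi$, by Theorem~\ref{Thm:Psi}(1) and the equations $F_{m_a}=0$. Hence $\Omega=i\ddb\Phi$ there, and by \eqref{Eq:Pullback}
\[
\gr_k^*\big(i\ddb\Phi\big)=\wpf .
\]

If $X$ leaves every compact subset of $\T(k)/\Mod(S)$, then by Mumford's criterion some $k_\gamma\ell_\gamma(X)$ tends to $4\pi^2/3$. The corresponding height tends to infinity, so $\gr_k(X)$ leaves every compact subset of $\M$. Since $\gr_k$ is equivariant and the action on $\T$ is proper, $\gr_k$ is proper. It is therefore a covering map.

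If any curve of $X$ is grafted, its collar shows that $\gr_k(X)$ has a curve of length $O(1/\min k)$. So a fixed point of $\T$ is its own only preimage when $\min k$ is large. The covering has degree one, and $\gr_k$ is a diffeomorphism. The form $\omega=(\gr_k)_*\wpf$ is invariant under $\Mod(S)$ and equals $i\ddb\Phi$ over each $\calU\cap B^*$. By Proposition~\ref{Prop:Curvature} it is K\"ahler, $Q$ is positive definite, and the holomorphic sectional curvature is bounded above by a negative constant.

\smallskip
\emph{Step 2: Extension across the boundary.} Work over $\calU$ in the coordinates $(s,u)$, where $t_a=u_a^{k_a}$. Put $\psi_a(m)=\psi(k_a^2m)$. The equations $F_{m_a}=0$ become
\begin{equation}\label{Eq:Extend}
\psi_a(m_a)=|u_a|^2\exp\big(\Psi_{m_a}/k_a\big).
\end{equation}
Both sides are smooth in $(s,u,m)$, including where $u_a=0$ and $m_a=m_a^0$. We have $\psi_a=k_a\varphi_a\psi_a'$. So, at a solution, the Jacobian of these equations in $m$ is
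\[
\psi_a'\,\big(\delta_{ac}-\varphi_a\Psi_{m_am_c}\big),
\]
which is invertible because the $\varphi_a$ are small.

Let $(s,u)$ be a boundary point over $\calU$. By compactness of $\calR_0$, some limit of the values $m(p)$ solves \eqref{Eq:Extend} at this point. The implicit function theorem gives a smooth solution nearby. Off the boundary this solution is a critical point, so by strict concavity it equals $m(p)$. Thus $m$ extends smoothly.

Subtract from $\Phi$ the pluriharmonic function $\sum m_a^0\log|t_a|^2$. Using $F_{m_a}=0$, the result is
\[
\Psi+\sum_a\Big(V_a-(m_a-m_a^0)V_a'-(m_a-m_a^0)\Psi_{m_a}\Big).
\]
The function $V_a-(m-m_a^0)V_a'$ has derivative $(m-m_a^0)/\varphi_a$, so it is smooth up to $m_a^0$. Hence $\omega$ has a smooth potential in the coordinates $(s,u)$.

Finally,
\[
\varphi_a|dw_a|^2=k_a^2\,\frac{\varphi_a}{|u_a|^2}\,|du_a|^2=\frac{k_a}{\psi_a'}\,\exp\big(\Psi_{m_a}/k_a\big)\,|du_a|^2,
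\]
and the last coefficient is smooth and positive. By the comparison in Proposition~\ref{Prop:Curvature}, the extended form is positive definite. By continuity it is invariant under the group of the chart, it satisfies $Q\geq0$, and it has the same bound on holomorphic sectional curvature.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Take the metric of Theorem~\ref{Thm:Graft}, with $k_0\geq2$. In a chart, each boundary stratum is an open subset of the fixed set of some of the rotations $u_a\mapsto e^{2\pi i/k_a}u_a$. These are induced by Dehn twists and are isometries. So the strata are totally geodesic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Group}]
A complete Riemannian orbifold of nonpositive curvature is developable \cite[Chapter III.$\mathcal G$]{BH}. Its universal cover is then a Hadamard manifold, and in our case it is K\"ahler. The orbifold fundamental group of $\M$ is $\Mod(S)$ modulo the finite kernel of its action on $\T$. Filling in the boundary kills the meridians $T_\gamma^{k_\gamma}$. So $\Mod(S)/\DT(k)$ acts on the universal cover of $\Mb(k)$ with finite kernel, properly, and with quotient $\Mb$. A group acting properly on a contractible manifold has the rational cohomology of the quotient.
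\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Manifold}]
We may assume that the given subgroup $\Gamma'$ is normal. Let $N\geq\max(3,k_0)$ be a multiple of its index, take $\Gamma_N$ and $k$ from Lemma~\ref{Lem:Level}, and put $\Gamma=\Gamma'\cap\Gamma_N$. Since $\DT(k)\subset\Gamma'$, we have $\Gamma\cap I(X_0)=\langle T_a^{k_a}\rangle$ for every $X_0$. So the coordinates $(s,u)$ are manifold charts on $\Mb_\Gamma$, and $\Mb_\Gamma$ is a finite orbifold cover of $\Mb(k)$. It is projective because it is finite over $\Mb$, and it inherits the metric of Theorem~\ref{Thm:Main}. Its universal cover is a K\"ahler Hadamard manifold, hence Stein \cite{GW} and diffeomorphic to $\R^{2\xi}$.

The last statement follows from Siu's argument \cite{Siu}. A homotopy equivalence from a compact K\"ahler manifold to $\Mb_\Gamma$ is homotopic to a harmonic map. This map has nonzero degree, so it has full rank at some point that maps into $\T/\Gamma$. Since $Q\geq0$, Siu's Bochner formula makes the curvature term vanish everywhere. Near the chosen point $Q$ is definite and the real rank is at least $4$, so the map is holomorphic or antiholomorphic there. By unique continuation it is so everywhere. It is injective on homology and its source is K\"ahler, so it contracts no subvariety. Having degree one, it is biholomorphic or conjugate biholomorphic.
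\end{proof}

\end{document}
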